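\documentclass[letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{statement}[theorem]{Statement}

\newcommand{\N}{\mathbb{N}}
\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\WKL}{\mathsf{WKL}_0}
\newcommand{\RT}{\mathsf{RT}}
\newcommand{\COH}{\mathsf{COH}}
\newcommand{\Dtwo}{\mathsf{D}^2_2}
\newcommand{\Sub}[1]{\Sigma^0_{#1}\text{-}\mathsf{Subset}}
\newcommand{\BS}{\mathrm{B}\Sigma}
\newcommand{\IS}{\mathrm{I}\Sigma}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\upto}{{\upharpoonright}}

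\title{The first-order part of Ramsey's theorem for pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ramsey's theorem for pairs and two colors implies the $\Sigma^0_2$ bounding scheme. A question going back to Cholak, Jockusch, and Slaman asks whether this scheme accounts for all of its arithmetical consequences.

We show that it does: $\WKL+\RT^2_2$ is $\Pi^1_1$ conservative over $\RCA+\BS^0_2$, and so the first-order part of $\RT^2_2$ is exactly $\BS_2$. The same holds for the pigeonhole principle for $\Sigma^0_2$ sets. The proof uses the largeness notion and the sequences of blocks from Flood's analysis of the packed Ramsey's theorem to decide nonstandardly many $\Sigma^0_1$ formulas in a single step.
\end{abstract}

\maketitle

\section{Introduction}

For $H\subseteq\N$, let $[H]^2$ be the set of two-element subsets of $H$. The set $H$ is \emph{homogeneous} for a coloring $f$ of pairs if $f$ is constant on $[H]^2$. Likewise, it is homogeneous for a coloring of numbers if that coloring is constant on $H$.

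\begin{statement}
$\RT^2_2$ says that every $f:[\N]^2\to 2$ has an infinite homogeneous set.
\end{statement}

We study this statement in second-order arithmetic. The base theory $\RCA$ consists of the basic axioms of arithmetic, $\Delta^0_1$ comprehension, and $\Sigma^0_1$ induction. The theory $\WKL$ adds that every infinite binary tree has a path. We write $\IS^0_n$ for induction for $\Sigma^0_n$ formulas, and $\BS^0_n$ for the bounding scheme
\[
(\forall x<a)(\exists y)\,\varphi(x,y)\ \to\ (\exists b)(\forall x<a)(\exists y<b)\,\varphi(x,y)
\qquad(\varphi\in\Sigma^0_n).
\]
The corresponding first-order theories are $\IS_n$ and $\BS_n$. The scheme $\BS^0_2$ lies strictly between $\IS^0_1$ and $\IS^0_2$. A theory is \emph{$\Pi^1_1$ conservative} over another if each $\Pi^1_1$ theorem of the first is a theorem of the second. The \emph{first-order part} of a theory is the set of its theorems in the language of first-order arithmetic. See \cite{HP,simpson} for background.

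The classical bounds on the first-order part of $\RT^2_2$ are as follows.

\begin{theorem}[Hirst \cite{hirst}]\label{thm.hirst}
$\RCA+\RT^2_2$ proves $\BS^0_2$.
\end{theorem}

\begin{theorem}[Cholak, Jockusch, and Slaman \cite{CJS}]
$\WKL+\IS^0_2+\RT^2_2$ is $\Pi^1_1$ conservative over $\RCA+\IS^0_2$.
\end{theorem}

This left open whether $\RT^2_2$ is $\Pi^1_1$ conservative over $\RCA+\BS^0_2$, and a long line of work has narrowed the gap. Chong, Slaman, and Yang proved conservativity for several consequences of $\RT^2_2$ \cite{CSY12}, and showed that $\RT^2_2$ does not imply $\IS^0_2$ \cite{CSY17}. Patey and Yokoyama \cite{PY} proved that $\WKL+\RT^2_2$ is conservative over $\RCA$ for $\forall\Pi^0_3$ sentences, that is, for universal closures of $\Pi^0_3$ formulas. Fiori-Carones, Ko{\l}odziejczyk, Wong, and Yokoyama \cite{FKWY} reduced the question to $\forall\Pi^0_5$ sentences. The closest results we know of are due to Le~Hou\'erou, Patey, and Yokoyama. They proved $\forall\Pi^0_4$ conservativity over $\RCA+\BS^0_2$ \cite{LPY4}, and $\Pi^1_1$ conservativity over $\RCA+\BS^0_2$ together with the well-foundedness of $\varepsilon_0$ \cite{LPYwf}. For arbitrarily many colors, the corresponding question was settled by Slaman and Yokoyama \cite{SY}, with answer $\BS^0_3$.

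We answer the question for two colors.

\begin{theorem}\label{thm.main}
$\WKL+\RT^2_2$ is $\Pi^1_1$ conservative over $\RCA+\BS^0_2$.
\end{theorem}

As in \cite{CJS}, we split $\RT^2_2$ into a cohesive part and a pigeonhole part. Write $C\subseteq^* R$ if $C\setminus R$ is bounded.

\begin{statement}
$\COH$ says that every sequence of sets $(R_i)_{i\in\N}$ has a \emph{cohesive} set: an infinite $C$ such that for each $i$, either $C\subseteq^* R_i$ or $C\subseteq^*\N\setminus R_i$.
\end{statement}

\begin{statement}
$\Dtwo$ says that for every $\Delta^0_2$ definable $A\subseteq\N$, there is an infinite set contained in $A$ or disjoint from $A$. The principle $\Sub{n}$ says the same for every $\Sigma^0_n$ definable $A$.
\end{statement}

We will show that $\Sub{2}$ can be added to the conservative theory in Theorem \ref{thm.main}. This answers the case $n=2$ of a question of Le~Hou\'erou, Patey, and Mimouni \cite{LPM}.

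\subsection{Outline}
Section \ref{sect.idea} explains the idea of the proof and its sources. Section \ref{sect.tools} collects the facts about $\BS^0_2$ that we need. In Section \ref{sect.blocks} we define largeness and prove the main combinatorial lemma. In Section \ref{sect.jump} we use it to build solutions to $\Dtwo$ whose jumps are $\Delta^0_2$, and in Section \ref{sect.sigma} we do the same for $\Sub{2}$. Section \ref{sect.conservation} contains the proof of Theorem \ref{thm.main}. Sections \ref{sect.summary} and \ref{sect.questions} list the results and some remaining questions.

\subsection{Deciding many formulas with one sequence of blocks}\label{sect.idea}

Suppose $A$ is a $\Delta^0_2$ subset of a model in which $\IS^0_2$ fails. A construction that consults $A$ may exhaust the model in a bounded number of steps. To control the jump of a solution, a single step must therefore decide $a$ many $\Sigma^0_1$ formulas, where $a$ is nonstandard.

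The natural way to do so is to keep one finite set inside $A$ and one outside, and to extend one of them whenever this makes a further formula true. There are at most $2a$ rounds. However, each round consults $A$, so the existence of a last round is an instance of $\Sigma^0_2$ induction. If we follow all possible values of $A$ instead, we enumerate a tree of bounded height, and an additional hypothesis is needed to see that the enumeration stops; compare \cite{CSY17,LPYwf}.

We avoid both difficulties with the method that Flood \cite{flood} used to make a theorem of Erd\H os and Galvin \cite{EG} effective. Certain finite sets are designated as \emph{blocks}. A set is \emph{large} if, given the number of colors, one can find a finite part of it in which every coloring has a homogeneous block. The point is that this finite part is chosen before the coloring is known. One then selects a sequence of blocks with a single color between any two of them, and applies Ramsey's theorem to the indices of the blocks \cite[Sections 2 and 3]{flood}.

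Our blocks are the finite sets that make a further formula true, relative to a \emph{guess} at an initial segment of $A$. We search for a guess and an interval witnessing largeness, and repeat this $4^{a+1}$ times. The search never consults $A$, so $\Sigma^0_1$ induction suffices to iterate it. The guesses may be wrong, and they may contradict one another. But each interval contains a block that is homogeneous for all later guesses, and finite Ramsey's theorem gives $a+1$ blocks on which the relevant guesses agree. These blocks would make $a+1$ of the $a$ formulas true. So at some point the search fails for every guess, including the correct one, and this failure provides the condition we want.

The rest of the proof follows known lines. We use the first-jump control of \cite{CJS}, quantifying over all partitions as in \cite{DJ,MP}. Meeting many requirements at each step of a construction along a cut is Shore's blocking method, used for Ramsey-type statements in \cite{CSY12,LPYwf}. Preserving $\BS^0_2$ by making the jump $\Delta^0_2$ in an auxiliary model is the approach of \cite{belanger,FKWY,LPYwf}. Ikari and Yokoyama \cite{IY} carry out first-jump control for $\RT^2_2$ in $\IS^0_2$. Sequences of finite sets with one color between any two also appear, as groupings, in \cite{PY}. The new ingredient is Lemma \ref{lemma.key}.

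\section{Tools for working with $\BS^0_2$}\label{sect.tools}

We write a model of second-order arithmetic as $(M,\cS)$. A \emph{set} is a member of $\cS$, and a \emph{class} is any subset of $M$. \emph{Finite} means coded by an element of $M$, and \emph{infinite} means unbounded in $M$. A class $Y$ is \emph{regular} if $Y\cap[0,t)$ is finite for each $t\in M$. In that case, $Y\upto t$ denotes the corresponding binary string of length $t$. Definitions of classes may use parameters from $M$ and $\cS$.

Finite objects are identified with their codes. We assume that a tuple or sequence is at least as large as its entries and its length, and is larger than its proper initial segments.

For $Z\subseteq M$, let $M[Z]$ be the structure whose sets are the subsets of $M$ that are $\Delta^0_1$ definable from $Z$. If $M\models\IS_1$, and $\IS^0_1$ and $\BS^0_2$ hold for formulas whose only set parameter is $Z$, then $M[Z]\models\RCA+\BS^0_2$; see \cite[Section IX.1]{simpson}.

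We rely on two known extension theorems, which we state together.

\begin{theorem}[H\'ajek \cite{hajek}; Chong, Slaman, and Yang \cite{CSY12}]\label{thm.known}
Suppose that $M$ is countable and $M[Z]\models\RCA+\BS^0_2$. Then there is an $\cS$ containing $Z$ such that $(M,\cS)\models\WKL+\COH+\BS^0_2$.
\end{theorem}

Here \cite{hajek} adds a path through a given tree while preserving $\BS^0_2$, and \cite{CSY12} adds a cohesive set for a given sequence (see also \cite{CJS,belanger}). Alternating these extensions gives the stated form.

The following standard facts hold in every model of $\RCA+\BS^0_2$ \cite{HP,hirst}. We often use them without comment.
\begin{enumerate}
\item The $\Sigma^0_2$ relations and the $\Delta^0_2$ relations are closed under bounded quantification.
\item Every $\Delta^0_2$ class is regular. Hence every nonempty $\Delta^0_2$ class has a least element.
\item Every coloring of an infinite set with finitely many colors has an infinite homogeneous subset.
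\end{enumerate}
We also use that $\RCA$ proves $\BS^0_1$, allows primitive recursion, and proves finite Ramsey's theorem in the following form: each $2$-coloring of the pairs from a set of size $4^k$ has a homogeneous set of size $k$.

\subsection{The jump}
We need a normal form for $\Sigma^0_1$ formulas that applies before any induction is known for their parameters. There is a primitive recursive relation $\theta(e,\alpha,\beta)$, preserved when the binary strings $\alpha$ and $\beta$ are extended, with the following property. For each $\Sigma^0_1$ formula $\varphi(\bar x,X,Y)$ there is a primitive recursive function $e_\varphi$ such that
\begin{equation}\label{eq.normal}
\varphi(\bar x,X,Y)\iff(\exists t)\,\theta(e_\varphi(\bar x),X\upto t,Y\upto t)
\end{equation}
holds in every model of $\IS_1$, for all regular $X$ and $Y$.

To obtain $\theta$, use the truth definition for bounded formulas. Let $\theta(e,\alpha,\beta)$ say that $e$ codes a formula $(\exists y)\delta$, with $\delta$ bounded and with values assigned to its free number variables, and that for some $y\leq|\alpha|$, the strings $\alpha$ and $\beta$ are long enough to evaluate $\delta$ and make it true. A bounded formula only depends on initial segments of its set parameters, so regularity suffices for \eqref{eq.normal}.

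From here through Section \ref{sect.sigma}, we fix a model
\[
(M,\cS)\models\WKL+\COH+\BS^0_2
\]
and a set $X\in\cS$.

\begin{defn}
For a regular class $Y$, let $J(Y)=\{e:(\exists t)\,\theta(e,X\upto t,Y\upto t)\}$. For a finite set $\sigma$ and a number $a$, let
\[
J_a(\sigma)=\{e<a:\theta(e,X\upto t,\sigma\upto t)\},
\]
where $t$ is least such that $\sigma\subseteq[0,t)$.
\end{defn}

Thus $J(Y)$ plays the role of the jump of $X\oplus Y$. The finite set $J_a(\sigma)$ is computable from $X$, has at most $a$ elements, and can only grow when $\sigma$ is end-extended. If $\sigma$ is an initial segment of a regular class $Y$, then $J_a(\sigma)\subseteq J(Y)$. If $Y$ is also infinite, then each $e\in J(Y)$ with $e<a$ belongs to $J_a(\sigma)$ for all long enough initial segments $\sigma$ of $Y$.

\begin{lemma}\label{lemma.preserve}
If $H$ is a regular class and $J(H)$ is $\Delta^0_2$ in $(M,\cS)$, then $M[X\oplus H]\models\RCA+\BS^0_2$.
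\end{lemma}
\begin{proof}
By \eqref{eq.normal}, each $\Sigma^0_1$ formula with set parameters $X$ and $H$ defines a $\Delta^0_2$ relation of $(M,\cS)$. Induction therefore holds for it. It also follows that each $\Sigma^0_2$ formula with these parameters defines a $\Sigma^0_2$ relation of $(M,\cS)$, so bounding holds for it.
\end{proof}

\section{Blocks and helper colorings}\label{sect.blocks}

No instance of $\Dtwo$ appears in this section. Its place is taken by a binary string $\tau$, which should be thought of as a guess at an initial segment of the instance.

\subsection{Largeness}
Put $N(a)=4^{a+1}$ and $r(a)=2^{N(a)}$.

\begin{defn}
A \emph{request} is a tuple $q=(a,\sigma_0,\sigma_1,\tau)$, where $a$ is a number, $\tau$ is a binary string, and $\sigma_0,\sigma_1\subseteq[0,|\tau|)$.

Let $Y$ be a set. A finite set $F\subseteq Y\cap[|\tau|,\infty)$ is a \emph{$(Y,q)$-block} if for every $d<2$ and every finite $\rho\subseteq Y\cap\tau^{-1}(d)$, there is a finite $\eta\subseteq F$ such that
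\[
|J_a(\sigma_d\cup\rho\cup\eta)|>|J_a(\sigma_d\cup\rho)|.
\]
\end{defn}

Taking $\rho=\emptyset$ shows that blocks are nonempty. Note that one block must serve both values of $d$ and all choices of $\rho$.

\begin{defn}
Let $q=(a,\sigma_0,\sigma_1,\tau)$ be a request. A set $Y$ is \emph{large for $q$} if there is a $w$ such that every coloring of $Y\cap[|\tau|,w)$ with $r(a)$ colors has a homogeneous $(Y,q)$-block. Otherwise $Y$ is \emph{small for $q$}.
\end{defn}

Whether a given $w$ witnesses largeness is computable from $X\oplus Y$. The proof of the next lemma uses only $\RCA$.

\begin{lemma}\label{lemma.key}
Let $Y$ be a set, let $a$ and $m_0$ be numbers, and let $\sigma_0,\sigma_1\subseteq[0,m_0)$ be finite. There is an $m\geq m_0$ such that $Y$ is small for $(a,\sigma_0,\sigma_1,\tau)$ for every binary string $\tau$ of length $m$.
\end{lemma}
\begin{proof}
Suppose not. Write $N=N(a)$ and $q(\tau)=(a,\sigma_0,\sigma_1,\tau)$. For each $m\geq m_0$ there is a pair $(\tau,w)$ such that $|\tau|=m$ and $w$ witnesses that $Y$ is large for $q(\tau)$. Since blocks are nonempty, $w>m$. The function sending $m$ to the least such pair exists by $\Delta^0_1$ comprehension. Iterating it by primitive recursion, we obtain finite sequences
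\[
m_0<m_1<\dots<m_N\qquad\text{and}\qquad\tau_0,\dots,\tau_{N-1}
\]
such that $|\tau_j|=m_j$ and $m_{j+1}$ witnesses that $Y$ is large for $q(\tau_j)$.

For each $j<N$, give $x\in Y\cap[m_j,m_{j+1})$ the color
\[
\langle\tau_l(x):j<l<N\rangle.
\]
This is defined because $|\tau_l|\geq m_{j+1}$ for $l>j$. At most $2^N=r(a)$ colors are used, so there is a homogeneous $(Y,q(\tau_j))$-block in $Y\cap[m_j,m_{j+1})$. Let $F_j$ be the least one. For $j<l<N$, let $g(j,l)$ be the constant value of $\tau_l$ on $F_j$.

By finite Ramsey's theorem, there are $d<2$ and indices $j_0<\dots<j_a<N$ such that $g(j_i,j_k)=d$ whenever $i<k\leq a$. Put $E_k=\bigcup_{i<k}F_{j_i}$ for $k\leq a+1$. Then
\begin{equation}\label{eq.agree}
E_k\subseteq Y\cap\tau_{j_k}^{-1}(d)\qquad\text{for each }k\leq a.
\end{equation}

We show by induction on $k\leq a+1$ that there is a finite $\rho\subseteq E_k$ with $|J_a(\sigma_d\cup\rho)|\geq k$. This is a $\Sigma^0_1$ statement, and it is trivial for $k=0$. Suppose $\rho$ witnesses it for some $k\leq a$. By \eqref{eq.agree}, the definition of a $(Y,q(\tau_{j_k}))$-block applies to $d$ and $\rho$. So there is an $\eta\subseteq F_{j_k}$ such that $\rho\cup\eta$ witnesses the statement for $k+1$.

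For $k=a+1$, we obtain a subset of $[0,a)$ with at least $a+1$ elements. This is a contradiction.
\end{proof}

\subsection{Choosing all helper colorings at once}
If $Y$ is small for $q$, then $\WKL$ gives a coloring of $Y$ with no homogeneous $(Y,q)$-block. We will pass to one of its color classes and repeat, possibly a nonstandard number of times. To keep this process definable, we obtain all the colorings in advance from a single path through a tree.

\begin{defn}
An \emph{address} is a finite sequence of pairs $(q,i)$, where $q=(a,\sigma_0,\sigma_1,\tau)$ is a request and $i<r(a)$. We write $\lambda$ for the empty address. Let $m(s)$ be the greatest length of a string $\tau$ in a request occurring in $s$, with $m(\lambda)=0$.

A \emph{system of helper colorings} is a sequence, in $\cS$, of functions $c_{s,q}:M\to r(a)$, one for each address $s$ and each request $q=(a,\sigma_0,\sigma_1,\tau)$. It determines sets $W_s$ by
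\[
W_\lambda=M,\qquad W_{s\cat(q,i)}=\{x\in W_s: x\geq|\tau|\text{ and }c_{s,q}(x)=i\}.
\]
\end{defn}

Membership in $W_s$ is checked by running through the entries of $s$, so the sequence $(W_s)$ belongs to $\cS$. We have $W_s\subseteq[m(s),\infty)$. If $s$ is an initial segment of $s'$, which we write as $s\preceq s'$, then $W_{s'}\subseteq W_s$.

\begin{lemma}\label{lemma.helpers}
There is a system of helper colorings such that whenever $W_s$ is small for $q$, none of the sets $W_{s\cat(q,i)}$ contains a $(W_s,q)$-block.
\end{lemma}
\begin{proof}
Given $s$ and $q=(a,\sigma_0,\sigma_1,\tau)$, call an $r(a)$-coloring of $W_s\cap[|\tau|,w)$ \emph{block-free} if it has no homogeneous $(W_s,q)$-block. It is enough to meet the following requirement for all $s$, $q$, and $w$.
\begin{quote}
$R(s,q,w)$: if $W_s\cap[|\tau|,w)$ has a block-free coloring, then the restriction of $c_{s,q}$ to this set is block-free.
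\end{quote}
Each requirement depends on finitely many values of the system, which we can list, and it is computable from $X$ and those values.

Given $n$, we can meet all requirements with $s,q,w<n$ by defining $c_{s,q}\upto n$, for $s,q<n$, by recursion on $s$. When we reach $s$, the set $W_s\cap[0,n)$ is already determined. For each request $q<n$, take the greatest $w\leq n$ such that $W_s\cap[|\tau|,w)$ has a block-free coloring. Such a $w$ exists because the empty coloring is block-free. Let $c_{s,q}\upto n$ be the least block-free coloring of this set, extended by zeros. Restrictions of block-free colorings are block-free, so the requirements are met.

Now list the arguments $(s,q,x)$ in order. Consider the tree of assignments of values to initial segments of this list that violate no requirement whose values have all been assigned. This tree is computable from $X$ and has computably bounded branching. It is infinite by the previous paragraph. So $\WKL$ gives a path \cite[Lemma IV.1.4]{simpson}, and any path is a system meeting every requirement.
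\end{proof}

\section{A $\BS^0_2$ proof of first-jump control}\label{sect.jump}

In this section we show that every instance of $\Dtwo$ has a solution to which Lemma \ref{lemma.preserve} applies. The solution is a class, and it need not belong to $\cS$.

Fix a system of helper colorings as in Lemma \ref{lemma.helpers}. Using $\COH$, fix a set $C\in\cS$ that is cohesive for the sequence $(W_s)$. The relation $C\subseteq^* W_s$ is $\Delta^0_2$: it is $\Sigma^0_2$, and its negation is equivalent to $C\subseteq^* M\setminus W_s$.

\subsection{Conditions}

\begin{defn}
A \emph{condition} is a pair $p=(\sigma,s)$, where $s$ is an address with $C\subseteq^* W_s$, and $\sigma\subseteq[0,m(s))$ is finite. We write $\sigma^p$ for $\sigma$.

A condition $(\sigma',s')$ \emph{extends} $(\sigma,s)$ if $s\preceq s'$ and $\sigma\subseteq\sigma'\subseteq\sigma\cup W_s$. It is an \emph{$a$-extension} of $(\sigma,s)$ if, in addition, $m(s')>a$ and
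\begin{equation}\label{eq.decide}
J_a(\sigma'\cup\eta)=J_a(\sigma')\qquad\text{for every finite }\eta\subseteq W_{s'}.
\end{equation}
\end{defn}

These are Mathias conditions with reservoir $W_s$, and \eqref{eq.decide} says that the first $a$ bits of the jump have been decided. Being a condition and being an $a$-extension are $\Delta^0_2$ relations. Between conditions, extension is transitive and is given by a $\Delta^0_1$ formula. An $a$-extension has code greater than $a$, and it is a $b$-extension for every $b\leq a$. Any extension of an $a$-extension of $p$ is again an $a$-extension of $p$.

\begin{lemma}[Deciding $a$ formulas]\label{lemma.step}
Let $(\sigma_0,s)$ and $(\sigma_1,s)$ be conditions, and let $a$ be a number. There is an $m$ with the following property. For every binary string $\tau$ of length $m$, there are $d<2$ and an $a$-extension $(\sigma',s')$ of $(\sigma_d,s)$ such that $\sigma'\setminus\sigma_d\subseteq\tau^{-1}(d)$.
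\end{lemma}
\begin{proof}
Obtain $m$ from Lemma \ref{lemma.key}, applied with $Y=W_s$ and $m_0=\max\{a+1,m(s)\}$. Given $\tau$ of length $m$, let $q=(a,\sigma_0,\sigma_1,\tau)$. Then $W_s$ is small for $q$.

By $\BS^0_2$, the function $c_{s,q}$ takes some value $i$ infinitely often on $C$. Let $s'=s\cat(q,i)$, so that $m(s')=m>a$. Since $C\subseteq^*W_s$, the set $C\cap W_{s'}$ is infinite. By cohesiveness, $C\subseteq^*W_{s'}$.

We claim that there are $d<2$ and a finite $\rho\subseteq W_s\cap\tau^{-1}(d)$ such that no finite $\eta\subseteq W_{s'}$ satisfies
\[
|J_a(\sigma_d\cup\rho\cup\eta)|>|J_a(\sigma_d\cup\rho)|.
\]
Otherwise each of the finitely many pairs $(d,\rho)$ has such an $\eta$. By $\BS^0_1$, there is a $w$ such that these sets $\eta$ can all be found inside $W_{s'}\cap[0,w)$. But then $W_{s'}\cap[0,w)$ is a $(W_s,q)$-block, contrary to Lemma \ref{lemma.helpers}.

Take $d$ and $\rho$ as in the claim, and let $\sigma'=\sigma_d\cup\rho$. Then $\sigma'\subseteq[0,m)$, so $(\sigma',s')$ is a condition extending $(\sigma_d,s)$. If $\eta\subseteq W_{s'}$ is finite, then $\sigma'\cup\eta$ end-extends $\sigma'$, and so $J_a(\sigma')\subseteq J_a(\sigma'\cup\eta)$. By the claim, the two sets are equal. This is \eqref{eq.decide}.
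\end{proof}

\subsection{The construction}
Without $\IS^0_2$, we cannot expect a construction with one step for each element of $M$. It is enough that the conditions used be cofinal in $M$. We therefore let the code of each condition be the number of formulas decided at the next step.

\begin{defn}
A \emph{chain} is an infinite $\Delta^0_2$ class $O$ of conditions such that whenever $p<p'$ are consecutive elements of $O$, the condition $p'$ is a $p$-extension of $p$. We write $H_O=\bigcup_{p\in O}\sigma^p$.
\end{defn}

\begin{lemma}\label{lemma.usechain}
If $O$ is a chain, then $H_O$ is regular and infinite, and $J(H_O)$ is $\Delta^0_2$.
\end{lemma}
\begin{proof}
Write $H=H_O$. If $p<p'$ are in $O$, then $O\cap[p,p']$ is finite, because $O$ is regular. By $\Delta^0_1$ induction along this finite set, each of its elements extends the earlier ones. It follows that $p'$ is a $p$-extension of $p$, whether or not the two are consecutive. It also follows that
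\begin{equation}\label{eq.satisfy}
H\cap[0,m(s))=\sigma\quad\text{and}\quad H\subseteq\sigma\cup W_s\qquad\text{for all }(\sigma,s)\in O.
\end{equation}
The numbers $m(s)$ occurring here are unbounded, so $H$ is regular.

To see that $H$ is infinite, fix $x$. By \eqref{eq.normal}, there is an $e$ such that for every regular $Y$, we have $e\in J(Y)$ exactly when $Y$ has an element greater than $x$. Choose $p<p'$ in $O$ with $e<p$, and write $p'=(\sigma,s)$. The set $\sigma\cup W_s$ is infinite, since $C\subseteq^*W_s$. Hence $e\in J(\sigma\cup W_s)$, and so $e\in J_p(\sigma\cup\eta)$ for some finite $\eta\subseteq W_s$. By \eqref{eq.decide}, $e\in J_p(\sigma)$. Since $\sigma$ is an initial segment of $H$, we get $e\in J(H)$. Thus $H$ has an element greater than $x$.

Now let $e$ be arbitrary, and take any $p<p'=(\sigma,s)$ in $O$ with $e<p$. We claim that $e\in J(H)$ if and only if $e\in J_p(\sigma)$. The implication from right to left holds because $\sigma$ is an initial segment of $H$. Conversely, suppose $e\in J(H)$. Since $H$ is regular and infinite, $e\in J_p(\sigma\cup\eta)$ for some initial segment $\sigma\cup\eta$ of $H$. By \eqref{eq.satisfy} we may take $\eta\subseteq W_s$, and then \eqref{eq.decide} gives $e\in J_p(\sigma)$. Consequently,
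\begin{align*}
e\in J(H)&\iff(\exists p,p'\in O)\big[e<p<p'\wedge e\in J_p(\sigma^{p'})\big],\\
e\notin J(H)&\iff(\exists p,p'\in O)\big[e<p<p'\wedge e\notin J_p(\sigma^{p'})\big].
\end{align*}
Both right-hand sides are $\Sigma^0_2$.
\end{proof}

\begin{lemma}\label{lemma.buildchain}
Let $\cP$ be a nonempty $\Sigma^0_2$ class of conditions. Suppose that for every $a$, every member of $\cP$ has an $a$-extension in $\cP$. Then $\cP$ contains a chain.
\end{lemma}
\begin{proof}
Write $p\in\cP$ as $(\exists t)\,\psi(p,t)$, where $\psi$ is $\Pi^0_1$. Let $U$ be the class of pairs $u=(p,t)$ satisfying $\psi$. For $u=(p,t)\in U$, let $G(u)$ be the least $(p',t')\in U$ such that $p'$ is a $u$-extension of $p$. Such pairs exist by hypothesis, and they form a $\Delta^0_2$ class, so there is a least one. The function $G:U\to U$ has a $\Delta^0_2$ graph, and
\begin{equation}\label{eq.increase}
p\leq u<p'\leq G(u).
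\end{equation}

Fix $u_0\in U$. A \emph{run} is a finite sequence $u_0,\dots,u_n$ such that $u_{i+1}=G(u_i)$ for all $i<n$. Being a run is $\Delta^0_2$. Every run can be extended by one term. Any two runs are comparable, since there can be no first position at which they differ.

We claim that the terms of the runs are unbounded. Suppose they are all less than $b$. The part of the graph of $G$ inside $[0,b)^2$ is finite, because $\Delta^0_2$ classes are regular. Using its code as a parameter, the statement ``there is a run $u_0,\dots,u_n$'' is equivalent to a $\Sigma^0_1$ formula in $n$. It holds for $0$ and is preserved under successor, so it holds for $n=b$. This gives $b+1$ strictly increasing numbers below $b$, which is impossible.

Let $O$ be the class of conditions that appear as first coordinates in some run. Then $O\subseteq\cP$. By the claim and \eqref{eq.increase}, $O$ is infinite, and each run lists an initial segment of $O$ in increasing order. So if $p<p'$ are consecutive in $O$, then $p'$ is a $u$-extension of $p$ for some $u\geq p$, and hence a $p$-extension.

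Finally, $O$ is $\Sigma^0_2$ by definition. Its complement is also $\Sigma^0_2$, since $p\notin O$ exactly when some run lists a condition greater than $p$ without listing $p$.
\end{proof}

\begin{theorem}\label{thm.delta}
For every $\Delta^0_2$ class $A$, there is an infinite regular class $H$, contained in $A$ or disjoint from $A$, such that $J(H)$ is $\Delta^0_2$.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma.usechain}, it suffices to find a chain $O$ such that $H_O$ is contained in $A$ or disjoint from $A$.

Let $\cP_1$ be the class of conditions $(\sigma,s)$ with $\sigma\subseteq A$. It is $\Delta^0_2$, and it contains $(\emptyset,\lambda)$. If it satisfies the hypothesis of Lemma \ref{lemma.buildchain}, we are done. Otherwise, fix $(\sigma_1,s_1)\in\cP_1$ and $a_1$ such that
\begin{equation}\label{eq.stuck}
(\sigma_1,s_1)\text{ has no $a_1$-extension in }\cP_1.
\end{equation}

Let $\cP_0$ be the class of conditions $(\sigma,s)$ with $s_1\preceq s$ and $\sigma\cap A=\emptyset$. It is $\Delta^0_2$, and it contains $(\emptyset,s_1)$. We check that it satisfies the hypothesis of Lemma \ref{lemma.buildchain}.

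Let $(\sigma_0,s)\in\cP_0$, and let $a$ be given. We may assume $a\geq a_1$. The pair $(\sigma_1,s)$ is a condition extending $(\sigma_1,s_1)$. Apply Lemma \ref{lemma.step} to $(\sigma_0,s)$, $(\sigma_1,s)$, and $a$ to obtain $m$. Since $A$ is regular, we may take $\tau=A\upto m$. We get $d<2$ and an $a$-extension $(\sigma',s')$ of $(\sigma_d,s)$ with $\sigma'\setminus\sigma_d\subseteq\tau^{-1}(d)$. If $d=1$, this is an $a_1$-extension of $(\sigma_1,s_1)$ in $\cP_1$, contrary to \eqref{eq.stuck}. So $d=0$, and $(\sigma',s')$ is an $a$-extension of $(\sigma_0,s)$ in $\cP_0$.
\end{proof}

\section{A tree proof for $\Sigma^0_2$ instances}\label{sect.sigma}

This section extends Theorem \ref{thm.delta} to $\Sigma^0_2$ classes. It is not needed for Theorem \ref{thm.main}.

A $\Sigma^0_2$ class need not be regular, and we cannot search for finite sets that avoid it. However, the number $m$ in Lemma \ref{lemma.step} does not depend on $\tau$. This bounds the possible extensions in advance, and lets us replace the search by a compactness argument. An asymmetric treatment of the two sides is also used for $\Sigma^0_2$ instances in \cite{LPM}.

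The compactness principle we need is Belanger's formalization \cite{belanger} of a theorem of Jockusch and Stephan \cite{JS}. We include the short proof.

\begin{lemma}\label{lemma.path}
Every infinite $\Delta^0_2$ binary tree $T$ has a $\Delta^0_2$ path.
\end{lemma}
\begin{proof}
By the limit lemma, $T$ is the pointwise limit of a sequence $(T_y)$ in $\cS$. Among the strings of length at most $y$ whose nonempty initial segments all lie in $T_y$, let $\alpha_y$ be the least one of maximal length. Let $D$ be cohesive for the sets $R_x=\{y:|\alpha_y|>x\wedge\alpha_y(x)=1\}$. Then $P=\{x:D\subseteq^*R_x\}$ is $\Delta^0_2$.

Fix $n$. By $\BS^0_2$, for all large enough $y$ the set $T_y$ agrees with $T$ on the strings of length at most $n$. For such $y\geq n$, we have $|\alpha_y|\geq n$ and $\alpha_y\upto n\in T$. By $\BS^0_2$ again, $\alpha_y\upto n=P\upto n$ for all large enough $y\in D$. So $P\upto n\in T$.
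\end{proof}

\begin{theorem}\label{thm.sigma}
For every $\Sigma^0_2$ class $A$, there is an infinite regular class $H$, contained in $A$ or disjoint from $A$, such that $J(H)$ is $\Delta^0_2$.
\end{theorem}
\begin{proof}
The class $\cP_1$ of conditions $(\sigma,s)$ with $\sigma\subseteq A$ is $\Sigma^0_2$. So, as in the proof of Theorem \ref{thm.delta}, we may assume that there are $(\sigma_1,s_1)\in\cP_1$ and $a_1$ satisfying \eqref{eq.stuck}. We will find a chain $O$ with $H_O\cap A=\emptyset$.

Write $x\in A$ as $(\exists t)\,\psi(x,t)$, where $\psi$ is $\Pi^0_1$, and let $A_n=\{x:(\exists t<n)\,\psi(x,t)\}$. These classes are uniformly $\Delta^0_2$, they increase with $n$, and their union is $A$. Let $\cQ$ be the $\Delta^0_2$ class of conditions $(\sigma,s)$ with $s_1\preceq s$. Every extension of a member of $\cQ$ is in $\cQ$.

For $p=(\sigma_0,s)\in\cQ$, put $a=\max\{p,a_1\}$, and let $B(p)$ be the least $b$ with the following property.
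\begin{quote}
There is an $m\leq b$ such that for each binary string $\tau$ of length $m$, there are $d<2$ and an $a$-extension $(\sigma',s')\leq b$ of $(\sigma_d,s)$ with $\sigma'\setminus\sigma_d\subseteq\tau^{-1}(d)$.
\end{quote}
Some $b$ has this property, by Lemma \ref{lemma.step} and $\BS^0_2$. The property is $\Delta^0_2$, so $B$ is defined on all of $\cQ$ and has a $\Delta^0_2$ graph. When $\tau=A_n\upto m$, the outcome $d=1$ is excluded by \eqref{eq.stuck}. Hence
\begin{equation}\label{eq.avoid}
\begin{gathered}
\text{for all $p\in\cQ$ and all $n$, there is a $p$-extension $p'\leq B(p)$ of $p$}\\
\text{such that }(\sigma^{p'}\setminus\sigma^p)\cap A_n=\emptyset.
\end{gathered}
\end{equation}

Let $p_0=(\emptyset,s_1)$. For a binary string $\alpha$ of length $n$, put
\[
O_\alpha=\{p_0\}\cup\{p:p_0<p<n\wedge\alpha(p)=1\}.
\]
Let $\alpha\in T$ if and only if
\begin{enumerate}
\item each $p\in O_\alpha$ belongs to $\cQ$ and satisfies $\sigma^p\cap A_n=\emptyset$,
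\item if $p<p'$ are consecutive in $O_\alpha$, then $p'$ is a $p$-extension of $p$ and $p'\leq B(p)$, and
\item $n\leq B(\max O_\alpha)$.
\end{enumerate}
The class $T$ is $\Delta^0_2$. It is closed under initial segments. This is clear for (1) and (2). For (3), suppose that shortening $\alpha$ to length $n'$ removes some elements of $O_\alpha$. If $p$ is the last element kept and $p'$ is the first one removed, then $n'\leq p'\leq B(p)$.

We show that $T$ has a string of each length $n$. Start at $p_0$. As long as possible, pass from the current condition $p$ to its least $p$-extension $p'$ such that $p'<n$, $p'\leq B(p)$, and $\sigma^{p'}\cap A_n=\emptyset$. This process uses only a bounded part of a $\Delta^0_2$ relation, and that part is finite. Since the codes increase, it produces a finite sequence with a last term $p$. The extension of $p$ given by \eqref{eq.avoid} must be at least $n$, so $B(p)\geq n$. Thus the sequence is $O_\alpha$ for some $\alpha\in T$ of length $n$.

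By Lemma \ref{lemma.path}, $T$ has a $\Delta^0_2$ path $P$. Let $O=\{p_0\}\cup\{p\in P:p>p_0\}$. If $O$ were bounded, it would have a greatest element $p$ by regularity, and (3) would give $B(p)\geq n$ for all $n$. So $O$ is infinite. It is a chain by (2), and $H_O\cap A=\emptyset$ by (1). Now apply Lemma \ref{lemma.usechain}.
\end{proof}

\section{Conservation}\label{sect.conservation}

We no longer keep $(M,\cS)$ and $X$ fixed. The model used in Sections \ref{sect.tools}--\ref{sect.sigma} serves only to produce one solution, and we choose a new one at each stage.

\begin{theorem}\label{thm.extension}
Suppose that $M$ is countable and $M[Z]\models\RCA+\BS^0_2$. Then there is an $\cS$ containing $Z$ such that
\[
(M,\cS)\models\WKL+\BS^0_2+\COH+\RT^2_2+\Sub{2}.
\]
\end{theorem}
\begin{proof}
We define classes $Z=Z_0,Z_1,\dots$, indexed by the standard natural numbers, such that each $M[Z_n]$ satisfies $\RCA+\BS^0_2$. At stage $n$ we treat one \emph{task} of $M[Z_n]$. A task is an infinite binary tree in $M[Z_n]$, a sequence of sets in $M[Z_n]$, or a class that is $\Sigma^0_2$ in $M[Z_n]$. Since $M$ is countable, we can arrange that every task of every $M[Z_n]$ is treated at some stage.

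At stage $n$, use Theorem \ref{thm.known} to choose $\cS_n$ containing $Z_n$ such that $(M,\cS_n)\models\WKL+\COH+\BS^0_2$. If the task is a tree or a sequence of sets, let $H\in\cS_n$ be a path or a cohesive set for it. If the task is a class $A$, obtain $H$ from Theorem \ref{thm.sigma}, applied in $(M,\cS_n)$ with $X=Z_n$. Put $Z_{n+1}=Z_n\oplus H$. Then $M[Z_{n+1}]\models\RCA+\BS^0_2$, in the first case because $Z_{n+1}\in\cS_n$, and in the second by Lemma \ref{lemma.preserve}.

Let $\cS$ consist of the sets that belong to some $M[Z_n]$. A formula has only standardly many parameters, so they all lie in one $M[Z_n]$. Hence $(M,\cS)\models\RCA+\BS^0_2$. By construction, it also satisfies $\WKL$, $\COH$, and $\Sub{2}$, and therefore $\Dtwo$.

It remains to derive $\RT^2_2$, which we do as in \cite{CJS}. Work in $(M,\cS)$, and let $f:[M]^2\to2$. Let $z_0<z_1<\cdots$ enumerate a set that is cohesive for the sets $\{y>x:f(x,y)=1\}$. Then $\lim_j f(z_i,z_j)$ exists for each $i$, and it is a $\Delta^0_2$ function of $i$. By $\Dtwo$, it has a constant value $d$ on some infinite set $I$. By $\BS^0_2$, for each finite $E\subseteq I$ there are arbitrarily large $j\in I$ such that $f(z_i,z_j)=d$ for all $i\in E$. Choosing such $j$ by primitive recursion gives an infinite homogeneous set for $f$.
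\end{proof}

\begin{remark}
To obtain Theorem \ref{thm.extension} without $\Sub{2}$, it is enough to treat $\Delta^0_2$ classes, using Theorem \ref{thm.delta} in place of Theorem \ref{thm.sigma}.
\end{remark}

The next corollary includes Theorem \ref{thm.main}.

\begin{corollary}\label{cor.conservation}
$\WKL+\COH+\RT^2_2+\Sub{2}$ is $\Pi^1_1$ conservative over $\RCA+\BS^0_2$.
\end{corollary}
\begin{proof}
Let $\varphi$ be arithmetical, and suppose that $\RCA+\BS^0_2$ does not prove $(\forall Z)\varphi(Z)$. Then some countable model of this theory, with first-order universe $M$, has a set $Z$ for which $\varphi(Z)$ fails. We have $M[Z]\models\RCA+\BS^0_2$, so Theorem \ref{thm.extension} applies. The resulting model has the same first-order universe and contains $Z$. So $\varphi(Z)$ fails there as well.
\end{proof}

\section{Summary of results}\label{sect.summary}

In terms of models of arithmetic, we have proved the following.

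\begin{theorem}
A countable model of $\IS_1$ is the first-order universe of a model of $\WKL+\RT^2_2$ if and only if it satisfies $\BS_2$.
\end{theorem}
\begin{proof}
One direction is Theorem \ref{thm.hirst}. For the other, apply Theorem \ref{thm.extension} with $Z=\emptyset$.
\end{proof}

In terms of provability, we have proved the following.

\begin{theorem}\
\begin{enumerate}
\item $\RCA+\RT^2_2$, $\WKL+\RT^2_2$, and $\RCA+\BS^0_2$ prove the same $\Pi^1_1$ sentences.
\item The first-order part of $\RCA+\RT^2_2$, and of $\WKL+\RT^2_2$, is axiomatized by $\BS_2$.
\item $\WKL+\BS^0_2+\COH+\Sub{2}$ is $\Pi^1_1$ conservative over $\RCA+\BS^0_2$. In particular, $\Sub{2}$ does not imply $\IS^0_2$ over $\RCA$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) follows from Theorem \ref{thm.hirst} and Corollary \ref{cor.conservation}. (2) follows from Theorem \ref{thm.hirst}, the preceding theorem, and the completeness theorem. (3) follows from Corollary \ref{cor.conservation} and Theorem \ref{thm.hirst}, since $\RCA+\BS^0_2$ does not prove $\IS^0_2$.
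\end{proof}

Benham, DeLapo, Dzhafarov, Solomon, and Villano \cite{GS} showed that $\COH+\Sub{2}$ is equivalent over $\RCA$ to the Ginsburg--Sands theorem for countable second-countable $T_1$ spaces. So (3) applies to that theorem as well.

\section{Further questions}\label{sect.questions}

Our proof is model-theoretic, and we have not examined its effect on the lengths of proofs. Polynomial bounds are known for restricted classes of sentences \cite{KWY,LP}.

\begin{question}
Can every proof of a $\Pi^1_1$ sentence in $\WKL+\RT^2_2$ be turned into a proof in $\RCA+\BS^0_2$ with at most a polynomial increase in length?
\end{question}

We have treated only the case $n=2$ of the following question from \cite{LPM}. For larger $n$, one would want a version of Lemma \ref{lemma.key} for iterated jumps.

\begin{question}
For $n\geq3$, is $\RCA+\BS^0_n+\Sub{n}$ $\Pi^1_1$ conservative over $\RCA+\BS^0_n$?
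\end{question}

Finally, countability was used in Theorems \ref{thm.known} and \ref{thm.extension}, but not in Sections \ref{sect.blocks}--\ref{sect.sigma}.

\begin{question}
Which uncountable models of $\BS_2$ can be expanded to models of $\RCA+\RT^2_2$?
\end{question}

\end{document}
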